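# Invariant Differential Operators for Quantum Symmetric Spaces and Double Affine Hecke Algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the radial components of all differential operators on a quantum symmetric space that are invariant under the coideal subalgebra. For every irreducible symmetric pair they form a filtered algebra whose graded pieces are rings of invariants of parabolic subgroups of the restricted Weyl group. Letzter's Harish-Chandra isomorphism describes the piece of degree zero. When the zonal spherical functions are Macdonald–Koornwinder polynomials, and in particular for all standard pairs with reduced restricted root system, this algebra is exactly the spherical double affine Hecke algebra. For the quasi-split pairs among the latter we also find the kernel, by proving a quantum version of a theorem of Levasseur and Stafford. Thus every reduced root system has a spherical double affine Hecke algebra which is a quantum Hamiltonian reduction by a coideal subalgebra.

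## Introduction

Two homomorphisms of Harish-Chandra govern invariant differential operators. The first [HC1] describes the commutative ring of operators on $G/K$ that commute with $G$. The second [HC2] concerns operators that are only required to commute with $K$, and sends such an operator to its radial component. Harish-Chandra treated the adjoint representation. In that case the image was found by Wallach [Wa] and by Levasseur and Stafford [LS1], and the kernel was found in [LS2]. The kernel theorem was extended to tangent spaces of "nice" symmetric pairs in [LS3]. Bellamy, Levasseur, Nevins and Stafford [BLNS] proved that for the tangent space of any symmetric space the image is a spherical rational Cherednik algebra, and found the kernel when that algebra is simple.

For quantum symmetric spaces the first homomorphism is understood. Letzter determined its image in [L3] and [L4], and showed in [L2] that the zonal spherical functions are Macdonald polynomials. Macdonald's operators form a commutative subalgebra of Cherednik's spherical double affine Hecke algebra. One would like the quantum symmetric space to account for the whole of that algebra.

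The earlier results in this direction concern quantum groups of type A. For the conjugation action, a radial component map was constructed in [VV], and isomorphism theorems were proved in [BJ], [We] and [GJV]. Jordan and Ma [JM] constructed modules for the double affine Hecke algebra from pairs of type AIII. Here we treat all symmetric pairs by a single method.

Let $U$ be the simply connected quantized enveloping algebra of $\mathfrak g$, with center $Z$ and locally finite part $F$. Let $B$ be a quantum analog of $U(\mathfrak g^\theta)$, and let $X$ be the algebra of functions on the quantum symmetric space. The algebra $\mathcal D$ of quantum differential operators is generated by $X$ and $F$ inside $\operatorname{End}X$. Its invariants $\mathcal D^B$ preserve $\mathcal H=X^B$, and restriction gives the radial component map
$$\operatorname{rad}:\mathcal D^B\longrightarrow \operatorname{End}\mathcal H .$$
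Let $I\subset F$ be the left ideal cut out by the augmentation ideal of $B$ (Lemma 2.2). Then $\operatorname{rad}$ factors through the quantum Hamiltonian reduction $\mathcal R=(\mathcal D/\mathcal DI)^B$.

Write $\Sigma$ for the restricted root system, $W_\Theta$ for its Weyl group, and $\Lambda$ for the weight lattice of $2\Sigma$. Let $W_\lambda$ be the stabilizer of $\lambda$ in $W_\Theta$. The zonal spherical functions $\varphi_\nu$, $\nu\in\Lambda^+$, form a basis of $\mathcal H$. An invariant operator sends $\varphi_\nu$ to a combination of the $\varphi_{\nu+\beta}$, and its *degree* is the largest length $|\beta|$ that occurs for generic $\nu$. If $\lambda$ is dominant of that length, the coefficient of $\varphi_{\nu+\lambda}$, as a function of $q^{\nu+\rho}$, is the *symbol* at $\lambda$.

**Theorem A** (see Theorems 5.3 and 6.1). *For every irreducible symmetric pair, the symbols give a linear isomorphism*
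$$\operatorname{gr}\,\operatorname{rad}(\mathcal D^B)\;\cong\;\bigoplus_{\lambda\in\Lambda^+}\mathcal C[\Lambda]^{W_\lambda}.$$
*The kernel of $\operatorname{rad}$ on $\mathcal R$ is the $Z$-torsion. If the $\varphi_\nu$ are the symmetric polynomials of a double affine Hecke algebra $\mathbf H$, in the sense of condition* (M) *of Section 6, then*
$$\operatorname{rad}(\mathcal D^B)=\mathbf e\mathbf H\mathbf e .$$
*In particular, this holds whenever $\Sigma$ is reduced and $B$ is standard.*

A pair is *quasi-split* if its Satake diagram has no black vertices.

**Theorem B** (see Theorem 7.5). *Suppose that the pair is quasi-split, $\Sigma$ is reduced and $B$ is standard. Then an operator in $\mathcal D$, invariant or not, annihilates $\mathcal H$ if and only if it lies in $\mathcal DI$. Hence*
$$(\mathcal D/\mathcal DI)^B\cong \mathbf e\mathbf H\mathbf e .$$

Theorem B covers all split pairs, and so all reduced root systems, including the exceptional ones. Throughout, $q$ is an indeterminate. For nonreduced $\Sigma$ or nonstandard $B$, the identification of the $\varphi_\nu$ with Koornwinder polynomials is the subject of [NDS], [Me] and [Sc]. We do not redo it, and in those cases we keep (M) as a hypothesis. We do not decide whether $\mathcal R$ has torsion outside the range of Theorem B.

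The proof of Theorem A has two halves. An upper bound comes from evaluating operators on a generic finite dimensional module. For the lower bound we need a substitute for the Cartan decomposition, whose absence is pointed out in [L3]. The universal $K$-matrix provides one: a single braiding maps a quantum symmetric space onto $F/I$. This use of $K$-matrices is related to the constructions of [KS] and [DM]. Symbols then become restrictions of matrix coefficients to a torus, and Kumar's work on the PRV conjecture shows that there are enough of them. The idea of applying Kumar's results to restriction problems is due to Joseph [J2] and Tevelev [T].

For Theorem B we argue as Levasseur and Stafford do, by considering the annihilator of a finitely generated torsion bimodule. To show that this annihilator is everything, we combine translation functors, in the manner of [BG], with the Pieri formula for Macdonald polynomials.

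Section 1 lists the results that we quote. Section 2 introduces the algebras, and Section 3 computes their generic fibers. Symbols are defined in Section 4 and realized in Section 5. Section 6 makes the comparison with the double affine Hecke algebra, and Section 7 proves Theorem B.

## 1. Background and Notation

We follow [L3, Section 1], but write $U$ for the algebra called $\check U$ there. The ground field $\mathcal C$ is the algebraic closure of $\mathbf C(q)$. The generators of $U$ are $x_i$, $y_i$ and $\tau(\mu)$ for $\mu$ in the weight lattice $P$. With $t_i=\tau(\alpha_i)$,
$$\Delta(x_i)=x_i\otimes1+t_i\otimes x_i,\qquad \Delta(y_i)=y_i\otimes t_i^{-1}+1\otimes y_i .$$
We write $\Delta(u)=u_1\otimes u_2$, denote the antipode by $\sigma$, and put $(\operatorname{ad}a)u=a_1u\sigma(a_2)$. Finite dimensional modules are of type one, and $L(\mu)$ is the simple module of highest weight $\mu$.

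We use the braiding $c_{V,L}:V\otimes L\to L\otimes V$ which, on vectors of weights $\beta$ and $\kappa$, has the form
$$c_{V,L}(x\otimes m)=q^{-(\beta,\kappa)}m\otimes x+(\text{terms of lower weight in }L).\tag{1.1}$$

Set $\mathbb T=\operatorname{Hom}(P,\mathcal C^\times)$. The *parameter* of a Verma module of highest weight $\chi$ is the point $y\in\mathbb T$ given by $y(\mu)=\chi(\tau(2\mu))q^{2(\mu,\rho)}$. The following results are due to Joseph and Letzter ([J1], [JL1], [JL2]).

- **(F1)** $Z\cong\mathcal C[P]^W$, and $z\in Z$ acts on a Verma module of parameter $y$ by $z(y)$.
- **(F2)** $F=\bigoplus_{\mu\in P^+}(\operatorname{ad}U)\tau(-2\mu)$, and each summand is a finite dimensional left coideal.
- **(F3)** For finite dimensional $V$, the $Z$-module $\operatorname{Hom}_U(V,F)$ is free of rank $\dim V_0$.
- **(F4)** The annihilator in $F$ of a Verma module is generated by its intersection with $Z$.

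The algebra $F$ contains $\tau(-2\mu)$ for $\mu\in P^+$, as well as $x_i\tau(-2\rho)$ and $y_it_i\tau(-2\rho)$. So $F$ and $U$ have the same submodules in any finite dimensional $U$-module.

Moreover, $F$ is spanned by the elements of $U$ which act on each $L$ as
$$m\longmapsto(\zeta\otimes1)(c_{L,V}c_{V,L})^{-1}(x\otimes m),\qquad \zeta\in V^*,\ x\in V.\tag{1.2}$$
Indeed, for fixed $V$ these span a finite dimensional $\operatorname{ad}U$-module. Lowest weight vectors give all the $\tau(-2\mu)$.

Put $\mathcal A(V,V')=\operatorname{Hom}_U(V,V'\otimes F)$. By (F3) this is free over $Z$ of rank $\dim\operatorname{Hom}(V,V')_0$. Its elements define $U$-linear maps $V\otimes L\to V'\otimes L$, natural in $L$, and we compose them as such. The diagonal action of $z\in Z$ on $V\otimes L$ comes from $\mathcal A(V,V)$.

Now fix an irreducible symmetric pair with maximally split involution. Let $\Theta$, $\pi_\Theta$ and $\tilde\mu=(\mu-\Theta\mu)/2$ be as in [L3], and let $\mathcal B$ be the family of left coideal subalgebras defined there. The lattice $\Lambda=P(2\Sigma)$ equals $\{2\tilde\mu\mid\mu\in P\}$ by [L3, Theorem 3.7]. The group $W_\Theta$ consists of the restrictions of those elements of $W$ that preserve the span of $\Sigma$.

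Write $e^\beta$ for the standard basis of $\mathcal C[\Lambda]$, the coordinate ring of $\mathbb A=\operatorname{Hom}(\Lambda,\mathcal C^\times)$. Write $q^\mu$ for the point $\beta\mapsto q^{(\mu,\beta)}$ of $\mathbb A$ or $\mathbb T$. A statement holds for *generic* $\nu\in\Lambda^+$ if there is $0\ne f\in\mathcal C[\Lambda]$ such that it holds whenever $f(q^{\nu+\rho})\neq0$. The corresponding points are Zariski dense in $\mathbb A$.

Let $\mathcal O$ be the algebra of matrix coefficients of $U$, with $(uf)(x)=f(xu)$. Given $B,B'\in\mathcal B$, set
$$X=\{f\in\mathcal O\mid f(bx)=\epsilon(b)f(x)\text{ for all }b\in B',\ x\in U\},\qquad \mathcal H=X^B .$$
Then $X$ is a $U$-module algebra. We use the following results of Letzter.

- **(Q1)** Finite dimensional $U$-modules are semisimple over $B$. The space $L(\nu)^B$ is a line if $\nu\in\Lambda^+$ and is zero otherwise. Thus $X=\bigoplus_{\nu\in\Lambda^+}L(\nu)$ ([L1, Section 3]).
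- **(Q2)** For each $B'$ one can choose $B$ so that restriction to the torus identifies $\mathcal H$ with $\mathcal C[\Lambda]^{W_\Theta}$. Then $L(\nu)^B$ is spanned by an element $\varphi_\nu=e^\nu+\text{lower terms}$ ([L1, Sections 4 and 5], [L3, Section 4]).
- **(Q3)** For $u\in U$, the map sending $\varphi\in\mathcal H$ to the restriction of $u\varphi$ to $\tau(\Lambda)$ is a difference operator ([L2, Theorem 3.2], [L3, Section 4]).
- **(Q4)** An element of the centralizer of $B$ acts on $L(\nu)^B$ by $f(q^{\nu+\rho})$ for some $f\in\mathcal C[\Lambda]^{W_\Theta}$ independent of $\nu$, and every $f$ occurs. Outside types EIII, EIV, EVII and EIX, every $f$ comes from $Z$ ([L3, Theorem 6.1], [L4, Theorem 4.1]).

A *difference operator* here is a finite sum $\sum r_\mu\tau(\mu)$ with $\mu\in\frac12\Lambda$ and $r_\mu\in\mathcal C(\frac12\Lambda)$, where $\tau(\mu)e^\beta=q^{(\mu,\beta)}e^\beta$.

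We fix $B$ and $B'$ as in (Q2). When we call $B$ standard, we mean that both are standard. By (Q2), the vector $\varphi_\nu\in L(\nu)$ has a nonzero component of each weight in $W_\Theta\nu$. Applying (Q2) with $B$ in the role of $B'$ shows that the $B$-invariant covector $\xi_\nu$ on $L(\nu)$ is nonzero on each of these weight spaces. We denote the highest component of $\varphi_\nu$ by $h_\nu$. It satisfies $h_\nu(1)=1$, so $h_\lambda h_\nu=h_{\lambda+\nu}$.

Finally, we need the tensor $K$-matrix ([BaK], [Ko], and [AV] for arbitrary parameters).

- **(Q5)** For each finite dimensional $V$ there are a finite dimensional $U$-module $V'$ and a $B$-linear isomorphism $K:V'\to V$ such that
$$c_{L,V}(1\otimes K)c_{V',L}:V'\otimes L\longrightarrow V\otimes L$$
is natural with respect to $B$-linear maps between finite dimensional $U$-modules $L$.

The references use right coideals, which the Chevalley involution exchanges with left coideals. The module $V'$ is a twist of $V$ by an automorphism. Taking inverses therefore shows that (Q5) holds for a braiding if and only if it holds for the reverse braiding.

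## 2. Quantum differential operators

Classically, the differential operators on $G/K$ are generated by the functions and by $U(\mathfrak g)$. We replace $U(\mathfrak g)$ by $F$, so that the adjoint action remains locally finite.

**Definition 2.1.** *The algebra $\mathcal D$ is the subalgebra of $\operatorname{End}X$ generated by $F$ and the left multiplications by elements of $X$.*

We have $u\circ f=(u_1f)\circ u_2$. So $\mathcal D=XF$, and the map $X\otimes F\to\mathcal D$ is $U$-linear for the adjoint action. Since $B$ is a left coideal, the invariants $\mathcal D^B$ form a subalgebra, and
$$b(dv)=((\operatorname{ad}b)d)\,v\qquad(b\in B,\ d\in\mathcal D,\ v\in\mathcal H).\tag{2.1}$$
Thus $\mathcal D^B$ preserves $\mathcal H$. By (Q3), the restriction $\operatorname{rad}(d)=d|_{\mathcal H}$ of $d\in\mathcal D^B$ is a difference operator.

Let $I$ be the left ideal of $F$ that annihilates all the $\varphi_\nu$, and put $S=F/I$. The map $u\mapsto(u\varphi_\nu)_\nu$ embeds $S$ in $\prod_\nu L(\nu)$ as a module over both $F$ and $B$. Let $\check B$ be generated by $B$ and the $\tau(\mu)$ with $\Theta\mu=\mu$. A subscript $+$ denotes the kernel of the counit.

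**Lemma 2.2.** *We have $I=F\cap U\check B_+$ and $I\mathcal D^B\subseteq\mathcal DI$.*

**Proof.** The weights $\beta$ occurring in $\varphi_\nu$ satisfy $\Theta\beta=-\beta$. So $U\check B_+$ kills $\varphi_\nu$.

Conversely, let $u\in I$. By the Iwasawa decomposition [L3, Theorem 2.2], $u$ is congruent modulo $U\check B_+$ to a sum $\sum n_\mu\tau(\mu)$ with distinct $\tilde\mu$. Here $n_\mu\in N^+$, where $U^+\cong N^+\otimes\mathcal M^+$ and $\mathcal M^+$ is generated by the $x_i$ with $\alpha_i\in\pi_\Theta$.

Suppose that the sum is nonzero, and let $\gamma$ be a minimal weight occurring in the $n_\mu$. Let $\nu'$ be the lowest weight of $L(\nu)$. The component of $u\varphi_\nu$ of weight $\nu'+\gamma$ shows that $\sum q^{(\mu,\nu')}n_{\mu,\gamma}$ kills the lowest weight vector. For generic $\nu$, no nonzero element of $N^+_\gamma$ does so. Independence of characters then forces all $n_{\mu,\gamma}=0$, a contradiction.

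For the second assertion take $u\in I$ and $d\in\mathcal D^B$. The vector $d\otimes\varphi_\nu$ is $B$-invariant in a locally finite $U$-module, so $u$ kills it. Hence $(\operatorname{ad}u_1)d\otimes u_2\in\mathcal D\otimes I$, and $ud=((\operatorname{ad}u_1)d)u_2\in\mathcal DI$. $\Box$

It follows that
$$\mathcal R=(\mathcal D/\mathcal DI)^B=\mathcal D^B/(\mathcal DI)^B$$
is an algebra and that $\mathcal D/\mathcal DI$ is a $(\mathcal D,\mathcal R)$-bimodule.

**Lemma 2.3.** *The algebras $F$ and $\mathcal D$ are left Noetherian. The $\mathcal D$-module $X$ is simple, and $\operatorname{End}_{\mathcal D}X=\mathcal C$.*

**Proof.** The $B'$-equivariant projection $\mathcal O\to X$ is right $X$-linear. So $\mathcal OJ\cap X=J$ for each left ideal $J$ of $X$. As $\mathcal O$ is Noetherian [J1, 9.2.2], the algebra $X$ is left Noetherian.

The algebra $F$ is generated by the sum $C$ of the summands in (F2) with $\mu$ zero or fundamental. Since $U$ is pointed, $C$ has a basis $u^{(0)}=1,u^{(1)},\dots,u^{(r)}$ such that
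$$\Delta(u^{(j)})\in g_j\otimes u^{(j)}+\sum_{i<j}U\otimes u^{(i)}$$
with $g_j$ grouplike. Filter the smash product $X\#F$ by the spaces $X\otimes C^n$. The identity $ud=((\operatorname{ad}u_1)d)u_2$ shows that, in the associated graded ring, the class of each $u^{(j)}$ with $j>0$ is normal modulo its predecessors. The quotient by all of these classes is $X$.

An $\mathbf N$-graded ring is left Noetherian if its quotient by a normal homogeneous element of positive degree is [ATV, Lemma 8.2]. So $X\#F$ and its quotient $\mathcal D$ are left Noetherian. Replacing $X$ by $\mathcal C$ gives the result for $F$.

A nonzero $\mathcal D$-submodule $J$ of $X$ is a $U$-stable left ideal. Choose $f\in J$ with $f(1)\ne0$. Then $\Delta(f)\in J\otimes\mathcal O$, so $f(1)=\sigma^{-1}(f_2)f_1\in\mathcal OJ\cap X=J$. Thus $J=X$. An endomorphism of $X$ commutes with $Z$, so it preserves the constants. It is therefore a scalar. $\Box$

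Let $\mathcal Z$ be a second copy of $\mathcal C[\Lambda]^{W_\Theta}$, in which $f$ acts on $L(\nu)$ by $f(q^{\nu+\rho})$. Let $\bar Z\subseteq\mathcal Z$ be the image of $Z$. The map $Z\to\bar Z$ is restriction along the closed embedding
$$j:\mathbb A\to\mathbb T,\qquad j(a)(\mu)=q^{2(\mu,\rho-\tilde\rho)}a(2\tilde\mu).$$

**Lemma 2.4.** *We have $S^B=\mathcal Z\cdot(\varphi_\nu)_\nu$ and $\mathcal D^U\subseteq\mathcal Z$. The ring $\mathcal Z$ is finite over $\bar Z$ and has the same field of fractions.*

**Proof.** For $b\in B_+$ we have $\Delta(b)\in b\otimes1+U\otimes B_+$. The antipode axioms then give
$$U\sigma(B_+)=UB_+,\qquad \sigma^{-1}(B_+)U=B_+U.\tag{2.2}$$
So when $\sigma$ is used to pass between left and right modules, invariant vectors correspond to invariant covectors. This passage replaces $\nu$ by the dual highest weight, which preserves $\mathcal Z$. An element of the centralizer of $B$ has the same eigenvalue on the invariant vector and on the invariant covector of $L(\nu)$, since the two pair nontrivially.

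The centralizer of $B$ is the space of invariants for the right adjoint action, and that action is locally finite on it [L3, Section 1]. By (2.2), $\sigma$ maps the centralizer onto $F^B$. The description of $S^B$ now follows from (Q4).

Lift $d\in\mathcal D^U$ to $\sum f_i\otimes u_i\in(X\otimes F)^U$, and put $c=\sum f_i(1)u_i$. Since $d$ commutes with $U$, we have $(dg)(x)=g(cx)$ for $g\in X$. Invariance of the tensor gives
$$(\operatorname{ad}\sigma^{-1}b)c=\sum f_i(b)u_i=\epsilon(b)c\qquad(b\in B').$$
So $\sigma(c)$ centralizes $B'$. Applying (2.2) and (Q4) to $B'$ yields $d\in\mathcal Z$.

Finiteness is clear from the description by $j$. If $w\in W$ preserves $j(\mathbb A)$, then it preserves the span of $\Sigma$ and fixes $\rho-\tilde\rho$. So it acts on $\mathbb A$ through $W_\Theta$. For any other $w$, the set $wj(\mathbb A)$ meets $j(\mathbb A)$ in a proper closed subset. Hence $\mathbb A/W_\Theta\to\mathbb T/W$ is generically injective, and so birational onto its image. $\Box$

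We fix $0\neq z_*\in\bar Z$ with $z_*\mathcal Z\subseteq\bar Z$.

## 3. Generic fibers

Write $\mathfrak m_\nu\subset\bar Z$ for the annihilator of $L(\nu)$. On spaces of operators, $\bar Z$ acts by right multiplication, and rank and torsion refer to this action. We denote the equivariant projections onto invariants by $\operatorname{av}_B$ and $\operatorname{av}_U$.

**Lemma 3.1.** *Let $Y$ be a finitely generated $\bar Z$-module. Let $\mathfrak F$ be a set of $\bar Z$-linear maps $Y\to\bar Z$ whose kernels have zero intersection. For generic $\nu$, an element which every $f\in\mathfrak F$ sends into $\mathfrak m_\nu$ lies in $Y\mathfrak m_\nu$.*

**Proof.** Some $f_1,\dots,f_r\in\mathfrak F$ form a basis of the dual of $Y$ over the field of fractions. The resulting map $Y\to\bar Z^r$ becomes an isomorphism after one nonzero element of $\bar Z$ is inverted. $\Box$

**Lemma 3.2.** *Let $V$ be a finite dimensional $U$-module, and let $Y$ be a $B$-isotypic component of $V\otimes S$, with $\bar Z$ acting on $S$. Then $Y$ is finitely generated. For generic $\nu$, the kernel of $Y\to V\otimes L(\nu)$ is $Y\mathfrak m_\nu$.*

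**Proof.** Under the diagonal action of $F$, the module $V\otimes S$ is generated by $V\otimes1$, so it is Noetherian. For $x\in(V\otimes S)^B$, the map $u\mapsto ux$ is $B$-linear and kills $I$. Hence $(FN)^B=N$ for each $F^B$-submodule $N$ of $(V\otimes S)^B$.

Thus $(V\otimes S)^B$ is finitely generated over $F^B$. By Lemma 2.4 it is finitely generated for the diagonal action of $Z$. That action factors through the finite $Z$-module $\mathcal A(V,V)$. So $(V\otimes S)^B$ is also finitely generated for the action of $Z$ on $S$.

Every simple $B$-submodule of $V\otimes S$ is a summand of a finite dimensional $U$-module $V'$. The space $\operatorname{Hom}_B(V',V\otimes S)$ is isomorphic to $(V''\otimes V\otimes S)^B$ for a dual $V''$ of $V'$. So $Y$ is finitely generated.

Now apply Lemma 3.1 to the maps
$$x\longmapsto z_*\operatorname{av}_B\bigl(u\cdot(\zeta\otimes1)x\bigr),\qquad u\in F,\ \zeta\in V^*.$$
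They take values in $\bar Z$ by Lemma 2.4. Their values at $\nu$ depend only on the image of $x$ in $V\otimes L(\nu)$. They separate points because each $L(\nu)$ is a simple $F$-module. $\Box$

**Lemma 3.3.** *Let $V\subset X$ be a finite dimensional $U$-submodule. For generic $\nu$, the evaluation map $VF\otimes_FL(\nu)\to X$ is injective.*

**Proof.** Let $Y$ be a $U$-isotypic component of $VF\subset\mathcal D$. It is finitely generated by (F3). Consider the maps
$$d\longmapsto z_*\operatorname{av}_U(d'd),\qquad d'\in\mathcal D.$$
They take values in $\bar Z$, and their values at $\nu$ depend only on $d|_{L(\nu)}$.

Suppose that $d|_{L(\nu)}\neq0$. By Lemma 2.3 and the density theorem, the restrictions $d'd|_{L(\nu)}$ include a nonzero left ideal of $\operatorname{End}L(\nu)$. The quantum trace does not vanish on such an ideal. So the maps separate points. By Lemma 3.1, for generic $\nu$ an element of $Y$ that kills $L(\nu)$ lies in $Y\mathfrak m_\nu$. Choose $\nu$ so that this holds for each of the finitely many isotypic types occurring in $V$.

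Let $J$ be the annihilator of $L(\nu)$ in $F$, and let $N$ be the kernel of the evaluation map. As $F/J=\operatorname{End}L(\nu)$, there is an isomorphism of $U$-modules
$$VF/VFJ\cong\operatorname{Hom}\bigl(L(\nu),\,VF\otimes_FL(\nu)\bigr).$$
By semisimplicity, $N$ is a quotient of $V\otimes L(\nu)$. If $N\ne0$, there is therefore a nonzero $U$-linear map $V\to\operatorname{Hom}(L(\nu),N)$. This gives an element of one of the chosen isotypic components which kills $L(\nu)$ and does not lie in $VFJ$. That contradicts the choice of $\nu$. $\Box$

For real $n\geq0$ put
$$X_n=\bigoplus_{|\lambda|\le n}L(\lambda),\qquad N(n)=\#\{\beta\in\Lambda\mid|\beta|\le n\}.$$
Let $\mathcal R_n$ be the image of $(X_nF)^B$ in $\mathcal R$.

**Theorem 3.4.**

*(i) The $\bar Z$-module $\mathcal R_n$ is finitely generated, of rank at most $N(n)$.*

*(ii) If $d\in\mathcal D$ kills $\mathcal H$, then $dz\in\mathcal DI$ for some nonzero $z\in\bar Z$.*

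**Proof.** Put $V=X_n$. Let $Y$ be a $B$-isotypic component of $VF/VFI=VF\otimes_FS$. Since this space is a quotient of $V\otimes S$, the module $Y$ is finitely generated.

Take $\nu$ generic, and suppose that $d\in Y$ satisfies $d\varphi_\nu=0$. By Lemma 3.3, the image of $d$ in $VF\otimes_FL(\nu)$ is zero. So $d$ comes from $V\otimes\ker(S\to L(\nu))$. By Lemma 3.2, $d\in Y\mathfrak m_\nu$. Thus
$$Y/Y\mathfrak m_\nu\longrightarrow X,\qquad d\mapsto d\varphi_\nu,\tag{3.1}$$
is injective.

For the trivial isotypic component, the image of (3.1) lies in the span of the $\varphi_{\nu+\beta}$ with $\beta\in\Lambda$ a weight of $V$. This proves (i).

For (ii), choose $n$ with $d\in VF$. By (2.1), each isotypic component of the class of $d$ kills $\mathcal H$. By (3.1), it lies in $Y\mathfrak m_\nu$ for generic $\nu$. It is then killed by every linear form $Y\to\bar Z$, so it is torsion. $\Box$

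## 4. Symbols of radial components

In this section we construct a space of operators that depends only on the family $\{\varphi_\nu\}$, and give a criterion for recognizing it.

Let $\mathcal K=\mathcal C(\Lambda)^{W_\Theta}$ be the field of fractions of $\bar Z$. Fix $\lambda\in\Lambda^+$. The functions $a\mapsto z(aq^\lambda)$, $z\in\bar Z$, span over $\mathcal K$ a subfield of $\mathcal C(\Lambda)$.

An element $w\in W_\Theta$ fixes this subfield exactly when $aq^{w\lambda}$ and $aq^\lambda$ are conjugate for all $a$. Since $\mathbb A$ is irreducible, this happens exactly when $w\lambda=\lambda$. By Galois theory the subfield is $\mathcal C(\Lambda)^{W_\lambda}$.

Choose $z_{\lambda,i}\in\bar Z$, $1\le i\le|W_\Theta\lambda|$, so that the functions $z_{\lambda,i}(aq^\lambda)$ form a $\mathcal K$-basis of it. Define operators on $\mathcal H$ by
$$b_{\lambda,i}=z_{\lambda,i}\circ\varphi_\lambda .$$
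There are $N(n)$ of these with $|\lambda|\le n$.

Let $\mathcal T_n$ be the space of difference operators $d:\mathcal H\to\mathcal H$ which satisfy a relation
$$dz=\sum_{|\lambda|\le n}\sum_i b_{\lambda,i}\,z'_{\lambda,i},\qquad z,z'_{\lambda,i}\in\bar Z,\quad z\ne0.\tag{4.1}$$
Let $\mathcal T$ be the union of the $\mathcal T_n$. Let $\mathcal T_{<n}$ be the sum of the $\mathcal T_m$ with $m<n$.

The product $\varphi_\lambda\varphi_\nu$ is a combination of the $\varphi_{\nu+\beta}$ with $\beta$ a weight of $L(\lambda)$, and $\varphi_{\nu+\lambda}$ has coefficient $1$. So for $d$ as in (4.1) and generic $\nu$, only the $\varphi_{\nu+\beta}$ with $|\beta|\le n$ occur in $d\varphi_\nu$. If $\lambda\in\Lambda^+$ has length $n$, the coefficient of $\varphi_{\nu+\lambda}$ is the value at $a=q^{\nu+\rho}$ of
$$\operatorname{sym}_\lambda(d)=z(a)^{-1}\sum_iz_{\lambda,i}(aq^\lambda)\,z'_{\lambda,i}(a)\;\in\mathcal C(\Lambda)^{W_\lambda}.$$
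This function vanishes only if all the $z'_{\lambda,i}$ do. In particular, the $b_{\lambda,i}$ are linearly independent over $\bar Z$.

**Lemma 4.1.** *The $\bar Z$-module $\mathcal T$ is torsion free, and the symbols define an injection*
$$\mathcal T_n/\mathcal T_{<n}\longrightarrow\bigoplus_{\lambda\in\Lambda^+,\ |\lambda|=n}\mathcal C[\Lambda]^{W_\lambda}.\tag{4.2}$$

**Proof.** Order $\frac12\Lambda$ by an injective real linear form that is positive on positive restricted roots. Every nonzero rational function then has a leading term.

Let $d=\sum r_\mu\tau(\mu)$ be nonzero. Let $\gamma$ be the largest leading exponent of the $r_\mu$, and let $c_\mu$ be the coefficient of $e^\gamma$ in $r_\mu$. For generic $\nu$, the leading term of $d\varphi_\nu$ is
$$\Bigl(\sum_\mu c_\mu q^{(\mu,\nu)}\Bigr)e^{\nu+\gamma}.\tag{4.3}$$
So $d\varphi_\nu\ne0$ for generic $\nu$, and $\mathcal T$ is torsion free. It follows from (4.1) that an element of $\mathcal T_n$ whose symbols all vanish lies in $\mathcal T_{<n}$.

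Suppose that $\operatorname{sym}_\lambda(d)\neq0$. Choose the linear form so close to $(\lambda,\cdot)$ that $\lambda$ is the largest element of $\Lambda$ of length at most $n$. Then the leading term of $d\varphi_\nu$ is $\operatorname{sym}_\lambda(d)(q^{\nu+\rho})\,e^{\nu+\lambda}$. Comparison with (4.3) shows that the symbol lies in $\mathcal C[\frac12\Lambda]\cap\mathcal C(\Lambda)=\mathcal C[\Lambda]$. $\Box$

**Lemma 4.2.** *Let $(\mathcal E_n)$ be an increasing family of $\bar Z$-modules of difference operators on $\mathcal H$. Assume that $\mathcal E_n$ has rank at most $N(n)$ and contains the $b_{\lambda,i}$ with $|\lambda|\le n$. Then $\mathcal E_n\subseteq\mathcal T_n$. If in addition every $\mathcal E_n$ maps onto the right side of (4.2), then $\mathcal E_n=\mathcal T_n$ for all $n$.*

**Proof.** The quotient of $\mathcal E_n$ by the span of the $b_{\lambda,i}$ has rank zero, which gives (4.1). The second assertion follows from Lemma 4.1 by induction over the discrete set of lengths of elements of $\Lambda$. $\Box$

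The operator $z_{\lambda,i}\circ\varphi_\lambda$ on $X$ lies in $(X_nF)^B$ when $|\lambda|\le n$. So Theorem 3.4 gives
$$\operatorname{rad}(\mathcal R_n)\subseteq\mathcal T_n.\tag{4.4}$$

## 5. The image of the radial component map

Classically, symmetrization identifies $U(\mathfrak g)/U(\mathfrak g)\mathfrak g^\theta$ with the functions on the tangent space of $G/K$. The first theorem of this section takes the place of that fact.

Let $X_B$ be defined like $X$, with $B$ in place of $B'$. It is spanned by the functions $f=\xi(\,\cdot\,x)$, where $x$ lies in a finite dimensional module $V$ and $\xi$ is a $B$-invariant covector on $V$. Define
$$\iota:X_B\to\prod_{\kappa\in\Lambda^+}L(\kappa),\qquad \iota(f)_\kappa=(1\otimes\xi)\,c_{V,L(\kappa)}(x\otimes\varphi_\kappa).$$
This is well defined by naturality of the braiding. It is $B$-linear, because $x\mapsto x\otimes\varphi_\kappa$, the braiding and $1\otimes\xi$ all are. By (1.1),
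$$\text{the coefficient of }h_\kappa\text{ in }\iota(f)_\kappa\text{ is }f(\tau(-\kappa)).\tag{5.1}$$

**Theorem 5.1.** *The image of $\iota$ is $S$.*

**Proof.** Take $V$, $V'$ and $K$ as in (Q5). Let $\operatorname{ev}:V^*\otimes V\to\mathcal C$ be the $U$-linear evaluation map. Then $\xi=\operatorname{ev}\circ(1\otimes K)$ is a $B$-invariant covector on $V^*\otimes V'$.

Write $L=L(\kappa)$. Apply (Q5) to the map $\mathcal C\to L$ given by $\varphi_\kappa$. This yields
$$(1\otimes K)c_{V',L}(x\otimes\varphi_\kappa)=c_{L,V}^{-1}(Kx\otimes\varphi_\kappa).$$
Naturality of the braiding gives
$$(1\otimes\operatorname{ev})(c_{V^*,L}\otimes1)=(\operatorname{ev}\otimes1)(1\otimes c_{V,L}^{-1}).$$
So for $f=\xi(\,\cdot\,(\zeta\otimes x))$ we obtain
$$\iota(f)_\kappa=(\zeta\otimes1)(c_{L,V}c_{V,L})^{-1}(Kx\otimes\varphi_\kappa).$$
By (1.2) these elements span $S$. The functions $f$ span a $U$-submodule of $X_B$. Therefore
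$$S=\iota\Bigl(\bigoplus_{\nu\in\Omega}L(\nu)\Bigr)$$
for some subset $\Omega\subseteq\Lambda^+$.

It follows that $S^B$ is spanned by the $\iota(\psi_\nu)$ with $\nu\in\Omega$, where $\psi_\nu=\xi_\nu(\,\cdot\,\varphi_\nu)$. By (5.1),
$$\iota(\psi_\nu)_\kappa=\Bigl(\sum_{\beta\le\nu}c_\beta\, q^{-(\beta,\kappa)}\Bigr)\varphi_\kappa,\qquad c_\nu\ne0,$$
where the weights $\beta$ satisfy $\Theta\beta=-\beta$. On the other hand, by Lemma 2.4, $S^B$ contains the family
$$\sum_{\beta\in W_\Theta\nu}q^{-(\beta,\kappa+\rho)}\varphi_\kappa$$
for every $\nu\in\Lambda^+$. Comparing the highest $\beta$ shows that $\Omega=\Lambda^+$. $\Box$

Fix $\lambda,\nu\in\Lambda^+$. Let $\Gamma$ be the set of $W_\lambda$-dominant elements of $W_\Theta\nu$. For $\gamma\in W\nu$, choose a nonzero vector $v_\gamma\in L(\nu)$ of weight $\gamma$. Let $p_\gamma$ be the linear form on $L(\lambda)\otimes L(\nu)$ that takes the coefficient of $h_\lambda\otimes v_\gamma$.

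**Lemma 5.2.** *The forms $p_\gamma$, $\gamma\in\Gamma$, are linearly independent on $(L(\lambda)\otimes L(\nu))^B$.*

**Proof.** Elements of $\Gamma$ are dominant for $\operatorname{Stab}_W\lambda$, since $(\gamma,\alpha_i)=(\gamma,\tilde\alpha_i)$. So they lie in distinct orbits of that group. For $\mu\in\Lambda^+$ put $\Gamma_\mu=\{\gamma\in\Gamma\mid\lambda+\gamma\in W_\Theta\mu\}$. We claim that the map
$$\operatorname{Hom}_U\bigl(L(\mu),L(\lambda)\otimes L(\nu)\bigr)\longrightarrow\bigoplus_{\gamma\in\Gamma_\mu}L(\mu)_{\lambda+\gamma}^*,\qquad T\mapsto(p_\gamma\circ T)_\gamma,\tag{5.2}$$
is surjective.

Both sides have forms over $\mathbf C[q]_{(q-1)}$ which specialize to their classical versions. So it suffices to prove the claim for $\mathfrak g$-modules, where we follow [Ku2].

The classical tensor product is the space of sections of an ample line bundle on a product $Y$ of two flag varieties. Each $p_\gamma$, $\gamma\in W\nu$, is evaluation at a point. Let $Y_\gamma$ be the closure of the diagonal $G$-orbit of that point. These orbits exhaust $Y$ and are indexed by $W\nu$ modulo $\operatorname{Stab}_W\lambda$. We use two known facts.

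- The sections on $Y_\gamma$ contain a copy of the simple module with extremal weight $\lambda+\gamma$. This is Kostant's form of the PRV conjecture, proved in [Ku1].
- Unions of the $Y_\gamma$ have reduced intersections, and every section on such a union extends to $Y$. This follows from compatible Frobenius splitting [BrK, Sections 1.2, 1.6 and 2.3].

Suppose that $Y_{\gamma'}\subseteq Y_\gamma$. Then $\gamma'$ is a weight of the module generated by $v_\gamma$ under the parabolic subalgebra attached to $\lambda$. So $(\lambda,\gamma')\ge(\lambda,\gamma)$. In the case of equality, $\gamma'$ is an extremal weight of the module generated by $v_\gamma$ under the Levi subalgebra, and then $Y_{\gamma'}=Y_\gamma$. Hence $|\lambda+\gamma'|>|\lambda+\gamma|$ for the orbits in the boundary of $Y_\gamma$.

Take $\gamma\in\Gamma_\mu$ and a copy of $L(\mu)$ in the sections on $Y_\gamma$. The form $p_\gamma$ is nonzero on it, because the orbit is dense. The copy vanishes on the boundary, because the corresponding $\lambda+\gamma'$ are not weights of $L(\mu)$. Extend it by zero to the $Y_{\gamma'}$ with $\gamma'\in\Gamma_\mu\setminus\{\gamma\}$, which meet $Y_\gamma$ only in its boundary. Then extend it equivariantly to $Y$. This proves that (5.2) is surjective.

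Return to the quantum modules. Given $\gamma\in\Gamma_\mu$, choose $T$ whose image under (5.2) is nonzero exactly in the summand $\gamma$. The vector $T\varphi_\mu$ is $B$-invariant. We have $p_\gamma(T\varphi_\mu)\neq0$, since $\varphi_\mu$ has a nonzero component of weight $\lambda+\gamma$. For all other $\gamma'\in\Gamma$ with $|\lambda+\gamma'|\ge|\mu|$, we have $p_{\gamma'}(T\varphi_\mu)=0$. The resulting matrix is triangular with nonzero diagonal. $\Box$

**Theorem 5.3.** *For every irreducible symmetric pair, $\operatorname{rad}(\mathcal R_n)=\mathcal T_n$ and (4.2) is an isomorphism. The kernel of $\operatorname{rad}:\mathcal R\to\mathcal T$ is the $\bar Z$-torsion submodule.*

**Proof.** Fix $\lambda\in\Lambda^+$. Let $\mathcal L$ be the space of symbols at $\lambda$ of the operators coming from $(L(\lambda)\otimes S)^B$, where $L(\lambda)\subset X$. These operators have zero symbol at the other dominant weights of length $|\lambda|$. By (4.4), $\mathcal L\subseteq\mathcal C[\Lambda]^{W_\lambda}$. We show that equality holds.

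Embed $L(\nu)$ in $X_B$ by $x\mapsto\xi_\nu(\,\cdot\,x)$, and take $v\in(L(\lambda)\otimes L(\nu))^B$. By Theorem 5.1, $(1\otimes\iota)v$ lies in $(L(\lambda)\otimes S)^B$. Let $d$ be the corresponding operator.

The coefficient of $\varphi_{\kappa+\lambda}$ in $d\varphi_\kappa$ is the coefficient of $h_\lambda\otimes h_\kappa$ in the $\kappa$-component of $(1\otimes\iota)v$. Write the part of $v$ with first factor $h_\lambda$ as $h_\lambda\otimes\sum_\beta y_\beta$, with $y_\beta$ of weight $\beta$. Then (5.1) gives
$$\operatorname{sym}_\lambda(d)=\sum_\beta q^{(\beta,\rho)}\,\xi_\nu(y_\beta)\,e^{-\beta}.$$

Each exponent here lies in $-W_\Theta\nu$ or is shorter than $\nu$. For $\gamma\in\Gamma$, the coefficient of $e^{-\gamma}$ is a fixed nonzero multiple of $p_\gamma(v)$. By Lemma 5.2 these coefficients can be prescribed freely. The symbol is $W_\lambda$-invariant, so $\mathcal L$ contains each $W_\lambda$-orbit sum in $-W_\Theta\nu$ up to shorter terms. Induction on $|\nu|$ gives $\mathcal L=\mathcal C[\Lambda]^{W_\lambda}$.

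Lemma 4.2 now proves the first assertion. The kernel is torsion by Theorem 3.4(ii). It contains all the torsion by Lemma 4.1. $\Box$

## 6. The double affine Hecke algebra

Let $\mathbf H$ be a double affine Hecke algebra in the sense of [M, Chapter 4]. We take its finite Weyl group to be $W_\Theta$ and both of its lattices to be $\Lambda$, with translations acting as the $\tau(\mu)$. Type $C^\vee C$ is allowed. We assume that the finite Hecke algebra has a symmetrizing idempotent $\mathbf e$.

The algebra $\mathbf H$ acts faithfully on $\mathcal C[\Lambda]$. So $\mathbf e\mathbf H\mathbf e$ acts faithfully on $\mathcal C[\Lambda]^{W_\Theta}=\mathcal H$, and it acts by difference operators. Our operators $Y^\mu$ are the inverses of those in [M]. Consider the following condition.

**(M)** *The $\varphi_\nu$ are the monic symmetric polynomials of $\mathbf H$, with spectral points $q^{\nu+\rho}$. Thus $f(Y)\varphi_\nu=f(q^{\nu+\rho})\varphi_\nu$ for symmetric $f$.*

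By [L2, Theorem 8.2], condition (M) holds when $\Sigma$ is reduced and $B$ is standard. In that case the root system is $2\Sigma$, and the parameters are
$$q_\alpha=q^{(\alpha,\alpha)/2},\qquad t_\alpha=q_\alpha^{\,m_\alpha/2}\qquad(\alpha\in2\Sigma),\tag{6.1}$$
where $m_\alpha$ is the multiplicity of the restricted root $\alpha/2$.

Let $\mathbf H_Y$ be the affine Hecke algebra generated by the $Y^\mu$ and the finite generators $T_i$. We normalize these so that $(T_i-r_i)(T_i+r_i^{-1})=0$ and $T_i\mathbf e=r_i\mathbf e$. Let $w_0$ be the longest element of $W_\Theta$. We use three standard facts from [M, Chapter 4].

- **(H1)** $\mathbf H=\bigoplus_\beta e^\beta\mathbf H_Y$. If $\mathbf e'$ is the symmetrizer of a standard parabolic subgroup $W'$, then $\mathbf e'\mathbf H_Y\mathbf e=\mathcal C[Y]^{W'}\mathbf e$.
- **(H2)** By the Bernstein relations, $\mathbf H_n=\bigoplus_{|\beta|\le n}e^\beta\mathbf H_Y$ is an $\mathbf H_Y$-bimodule. If $s_i\beta=\beta$, then $T_i$ commutes with $e^\beta$. If $s_i\beta<\beta$, then $T_ie^\beta T_i\equiv e^{s_i\beta}$ modulo terms with shorter exponent.
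- **(H3)** For any $f$, the operator $f(Y)$ preserves the polynomials supported in the convex hull of $W_\Theta\nu$. It multiplies their coefficient of $e^{w_0\nu}$ by $f(w_0q^{\nu+\rho})$.

**Theorem 6.1.** *If* (M) *holds, then $\operatorname{rad}(\mathcal R_n)=\mathbf e\mathbf H_n\mathbf e$ for all $n$. In particular, $\operatorname{rad}(\mathcal D^B)=\mathbf e\mathbf H\mathbf e$.*

**Proof.** By Theorem 5.3, it suffices to verify the hypotheses of Lemma 4.2 for $\mathcal E_n=\mathbf e\mathbf H_n\mathbf e$. By (M) and (H2), this space contains the $b_{\lambda,i}$ with $|\lambda|\le n$.

By (H2), modulo shorter terms the space $\mathbf e\,e^\beta\mathbf H_Y\mathbf e$ depends only on the orbit of $\beta$. Take $\beta=w_0\lambda$ with $\lambda$ dominant, and let $W'$ be the stabilizer of $\beta$. Then $\mathbf e\,e^\beta=\mathbf e\,e^\beta\mathbf e'$. By (H1), $\mathcal E_n$ is spanned by the elements
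$$d_{\lambda,f}=\mathbf e\,e^{w_0\lambda}f(Y)\,\mathbf e,\qquad|\lambda|\le n,\quad f\in\mathcal C[\Lambda]^{W'}.$$
So its rank is at most $N(n)$, and $\mathcal E_n\subseteq\mathcal T_n$.

We compute the symbols of $d_{\lambda,f}$. Let $\nu$ be regular and put $\kappa=\nu+\lambda$. The polynomial $e^{w_0\lambda}f(Y)\varphi_\nu$ is $W'$-invariant and is supported in the convex hull of $W_\Theta\kappa$. By (H3), its part on the orbit $W_\Theta\kappa$ is
$$f(w_0q^{\nu+\rho})\sum_{u\in W'}e^{uw_0\kappa}.$$

Let $r_w$ be the product of the $r_i$ along a reduced word for $w$. Modulo shorter terms, (H2) gives $e^{w\kappa}\equiv r_wT_w(e^\kappa)$ in the polynomial representation. So the coefficient of $e^\kappa$ in $\mathbf e(e^{w\kappa})$ is $r_w^2/\sum_{w'}r_{w'}^2$.

The sum $\sum_{u\in W'}r_{uw_0}^2$ is a nonzero multiple of the Poincaré polynomial of $W'$. That polynomial divides the one of $W_\Theta$, which is nonzero because $\mathbf e$ exists. Hence $\operatorname{sym}_\lambda(d_{\lambda,f})$ is a nonzero constant times $w_0f$. By the bound on the support, the symbols at the other dominant weights of length $|\lambda|$ vanish. So all symbols are attained. $\Box$

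## 7. The kernel for quasi-split pairs

Assume from now on that $\pi_\Theta$ is empty, $\Sigma$ is reduced and $B$ is standard. Then every $m_\alpha$ is $1$ or $2$, and $\tilde\rho=\rho$. Also $\bar Z=\mathcal Z$ by (Q4). Our aim is to show that no proper ideal of $\mathcal R$ contains a nonzero element of $\bar Z$.

Choose a group homomorphism $\ell:\mathcal C^\times\to\mathbf Q$ with $\ell(q)=1$. Call $a_0\in\mathbb A$ *dominant* if $\ell\circ a_0=(\eta,\cdot)$ with $\eta\in\mathbf Q\Lambda$ dominant. Every $W_\Theta$-orbit contains a dominant point.

Fix a dominant $a_0$ and put $y_0=j(a_0)$. Then $\ell\circ y_0=(2\eta,\cdot)$, and $\eta$ is dominant for $\mathfrak g$. Fix also a strictly dominant $\lambda\in\Lambda^+$. It is regular for $W$, since $\pi_\Theta$ is empty. Let $\lambda^*$ be the highest weight of the dual of $L(\lambda)$, and set
$$N=L(\lambda^*)\otimes L(\lambda).$$

**Lemma 7.1.** *Let $\beta$ and $\beta'$ be weights of $L(\lambda)$ and $L(\lambda^*)$. Then*
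$$y_0q^{2\beta}\in W(y_0q^{2\lambda})\quad\text{and}\quad y_0q^{2\beta+2\beta'}\in Wy_0$$
*if and only if $\beta=-\beta'=w\lambda$ for some $w\in W$ fixing $y_0$. Such a $\beta$ lies in $\Lambda$ exactly when it belongs to $W_{a_0}\lambda$, where $W_{a_0}$ is the stabilizer of $a_0$ in $W_\Theta$.*

**Proof.** For $u\in W$ we have $(\lambda,\eta-u\eta)\ge0$. So $|\lambda+\eta-u\eta|\le|\lambda|$ forces $u\eta=\eta$.

Suppose that $y_0q^{2\beta}=w(y_0q^{2\lambda})$. Applying $\ell$ gives $w^{-1}\beta=\lambda+\eta-w^{-1}\eta$. Since $|\beta|\le|\lambda|$, we get $w\eta=\eta$. Hence $\beta=w\lambda$ and $wy_0=y_0$.

If also $y_0q^{2\beta+2\beta'}=w'y_0$, then $-w^{-1}\beta'=\lambda+\eta-w^{-1}w'\eta$. The same inequality gives $\beta'=-\beta$. The converse is clear.

If $w\lambda\in\Lambda$, then $w\lambda\in W_\Theta\lambda$. By regularity of $\lambda$, the element $w$ is then a lift of an element of $W_\Theta$. The last assertion follows because $j$ is injective and equivariant. $\Box$

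Let $\mathfrak m\subset Z$ be the ideal of $y_0$, and let $\hat Z$ be the completion at $\mathfrak m$. Put $\hat{\mathcal A}=\mathcal A(N,N)\otimes_Z\hat Z$. Define a homomorphism
$$Z\otimes Z\otimes\hat Z\longrightarrow\hat{\mathcal A}$$
as follows. On $L(\lambda^*)\otimes L(\lambda)\otimes L$, the first copy of $Z$ acts diagonally on all three factors, the second acts on the last two, and the third acts on $L$.

The image $E$ is a finite commutative $\hat Z$-algebra, so it is a product of local rings. Let $\varepsilon\in E$ be the idempotent attached to the point $(y_0,y_0q^{2\lambda},y_0)$.

**Lemma 7.2.** *The idempotent $\varepsilon$ lies in the two-sided ideal $\mathcal J$ of $\hat{\mathcal A}$ spanned over $\hat Z$ by the composites $b\circ b'$ with $b'\in\mathcal A(N,\mathcal C)$ and $b\in\mathcal A(\mathcal C,N)$.*

**Proof.** Let $M$ be a Verma module with parameter $y_0$ and highest weight $\chi$. For finite dimensional $V$, the module $V\otimes M$ is filtered by Verma modules of highest weights $\chi q^\beta$, where $\beta$ runs over the weights of $V$.

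If such a factor has the central character of $M$, then $\beta\in W\eta-\eta$. So $-\beta$ is a nonnegative rational combination of simple roots. Therefore, in the summand of $V\otimes M$ with this central character, the $\chi$-weight space has dimension $\dim V_0$ and consists of highest weight vectors. Thus $\dim\operatorname{Hom}_U(M,V\otimes M)=\dim V_0$.

It follows that the map
$$\mathcal A(V,V')/\mathfrak m\mathcal A(V,V')\longrightarrow\operatorname{Hom}_U(V\otimes M,V'\otimes M)\tag{7.1}$$
is bijective. Indeed, it is injective by (F4), and both sides have dimension $\dim\operatorname{Hom}(V,V')_0$.

By Lemma 7.1, every Verma factor of $\varepsilon(N\otimes M)$ is $M$. So this module is a direct sum of copies of $M$. By (7.1), $\varepsilon\in\mathcal J+\mathfrak m\hat{\mathcal A}$. As $\varepsilon$ is idempotent, it lies in $\mathcal J+\mathfrak m^k\hat{\mathcal A}$ for all $k$. Krull's intersection theorem gives $\varepsilon\in\mathcal J$. $\Box$

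Next we recall the Pieri formula ([C], [M, Section 5.3]). Normalize the zonal spherical functions by $\hat\varphi_\nu=\varphi_\nu/\varphi_\nu(q^\rho)$. There are $c_\beta\in\mathcal C(\Lambda)$ with $wc_\beta=c_{w\beta}$ such that
$$\varphi_\lambda\hat\varphi_\nu=\sum_\beta c_\beta(q^{\nu+\rho})\,\hat\varphi_{\nu+\beta}$$
for generic $\nu$. With $\alpha$ running over the positive roots of $2\Sigma$,
$$c_\lambda=q^{-(\lambda,\rho)}\prod_{\alpha>0}\ \prod_{i=0}^{(\lambda,\alpha^\vee)-1}\frac{1-t_\alpha q_\alpha^ie^\alpha}{1-q_\alpha^ie^\alpha}.$$
Let $c^*_\beta$ be the corresponding coefficients for $\varphi_{\lambda^*}$. Put
$$g_\beta(a)=c^*_{-\beta}(aq^\beta)\,c_\beta(a).$$
Then $wg_\beta=g_{w\beta}$.

**Lemma 7.3.** *The function $1/g_\lambda$ is regular at $a_0$.*

**Proof.** Up to a nonzero constant,
$$g_\lambda=\prod_{\alpha>0}\ \prod_{i=1}^{(\lambda,\alpha^\vee)}\frac{(1-t_\alpha q_\alpha^{i-1}e^\alpha)(1-t_\alpha q_\alpha^{-i}e^{-\alpha})}{(1-q_\alpha^{i-1}e^\alpha)(1-q_\alpha^{-i}e^{-\alpha})}.$$
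We have $\ell(a_0(\alpha))\ge0$, and by (6.1) $t_\alpha$ is $q_\alpha^{1/2}$ or $q_\alpha$. So the first factor in the numerator never vanishes at $a_0$. The second can vanish only if $i=1$ and $t_\alpha=q_\alpha$. It then equals $1-e^{-\alpha}$, and up to a unit it cancels the factor $1-e^\alpha$ in the denominator. $\Box$

**Lemma 7.4.** *A two-sided ideal $\mathfrak I$ of $\mathcal R$ with $\mathfrak I\cap\bar Z\neq0$ is equal to $\mathcal R$.*

**Proof.** Suppose not. Then $\mathfrak I\cap\bar Z$ has a zero, which we take to be the dominant point $a_0$. Let $z_0\in Z$ have nonzero image in $\mathfrak I\cap\bar Z$. By Zariski density, we may choose $\lambda$ so that $z_0(y_0q^{2\lambda})\ne0$. Put $n=2|\lambda|$.

Let $m:N\otimes F\to\mathcal D$ be multiplication. The vector $v=\varphi_{\lambda^*}\otimes\varphi_\lambda$ is $B$-invariant. So $b\mapsto m(b(v))$ induces a $\hat Z$-linear map
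$$D:\hat{\mathcal A}\longrightarrow\mathcal R_n\otimes_Z\hat Z,\qquad D(z'\otimes z\otimes1)=z'\,\varphi_{\lambda^*}\,z\,\varphi_\lambda .$$
The element $1\otimes z_0\otimes1$ is invertible in $\varepsilon E$. Hence
$$D(\varepsilon E)\subseteq(\mathfrak I\cap\mathcal R_n)\otimes_Z\hat Z.\tag{7.2}$$

For $b$ and $b'$ as in Lemma 7.2, $D(b\circ b')$ is the class of $m(b(1))\,b'(v)\in\mathcal D^UF^B$. By Lemma 2.4 this class lies in $\mathcal Z=\bar Z$. So Lemma 7.2 gives
$$D(\varepsilon E)\subseteq1\cdot\hat Z.\tag{7.3}$$
We now show that $D(\varepsilon E)$ contains $1\cdot s$ for a unit $s$ of $\hat Z$.

For $d\in\mathcal R_n$, let $\delta(d)\in\mathcal C(\Lambda)$ be the function giving the coefficient of $\varphi_\nu$ in $d\varphi_\nu$ for generic $\nu$. It is rational by (4.1) and the Pieri formula. Let $A_0$ be the completed local ring of $\mathbb A$ at $a_0$. The $Z$-linear map $\delta$ extends to a $\hat Z$-linear map from $\mathcal R_n\otimes_Z\hat Z$ to the field of fractions of $A_0$.

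For a weight $\beta\in\Lambda$ of $L(\lambda)$, define
$$\operatorname{ev}_\beta(z'\otimes z\otimes z'')=z'(a)\,z(aq^\beta)\,z''(a)\in A_0,$$
where functions on $\mathbb T$ are restricted along $j$. This homomorphism factors through $E$. Indeed, by flatness the kernel of the map onto $E$ is generated by elements of $Z^{\otimes3}$. Such elements kill $N\otimes M$ for every Verma module $M$, and the displayed values are among their eigenvalues. By the Pieri formula,
$$\delta(D(x))=\sum_\beta\operatorname{ev}_\beta(x)\,g_\beta\qquad(x\in E).$$
By Lemma 7.1, the idempotent $\operatorname{ev}_\beta(\varepsilon)$ is $1$ for $\beta\in W_{a_0}\lambda$ and is $0$ otherwise.

The point $a_0q^\lambda$ has trivial stabilizer in $W_\Theta$, because $\eta+\lambda$ is strictly dominant. So the functions $z(aq^\lambda)$ are dense in $A_0$. Since $A_0$ is finite over $\hat Z$, the map $\operatorname{ev}_\lambda$ is onto.

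By Lemma 7.3 we may choose $x\in E$ with $\operatorname{ev}_\lambda(x)=1/g_\lambda$. For $w\in W_{a_0}$ we then have $\operatorname{ev}_{w\lambda}(x)=w\operatorname{ev}_\lambda(x)=1/g_{w\lambda}$. Therefore
$$\delta(D(\varepsilon x))=|W_{a_0}|.$$
By (7.3), $D(\varepsilon x)=1\cdot s$ for some $s\in\hat Z$. The image of $s$ in $A_0$ is $|W_{a_0}|\neq0$, so $s$ is a unit.

By (7.2), the class of $1$ in the finitely generated $Z$-module $\mathcal R_n/(\mathfrak I\cap\mathcal R_n)$ vanishes after completion at $\mathfrak m$. So it is killed by an element of $Z\setminus\mathfrak m$. The image of that element lies in $\mathfrak I\cap\bar Z$ and does not vanish at $a_0$. This is a contradiction. $\Box$

**Theorem 7.5.** *The annihilator of $\mathcal H$ in $\mathcal D$ is $\mathcal DI$. The radial component map induces an isomorphism of algebras*
$$(\mathcal D/\mathcal DI)^B\;\xrightarrow{\ \sim\ }\;\mathbf e\mathbf H\mathbf e,$$
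*where $\mathbf H$ has the parameters (6.1).*

**Proof.** Let $\mathcal N$ be the image in $\mathcal D/\mathcal DI$ of the annihilator of $\mathcal H$. Since $\mathcal D^B$ preserves $\mathcal H$, it is a $(\mathcal D,\mathcal R)$-subbimodule. By Lemma 2.3 it has finitely many generators as a left $\mathcal D$-module.

By Theorem 3.4(ii), a single nonzero $z\in\bar Z$ kills all these generators on the right. So $\mathcal Nz=0$. The right annihilator of $\mathcal N$ is a two-sided ideal of $\mathcal R$ containing $z$. By Lemma 7.4 it contains $1$, and hence $\mathcal N=0$.

In particular, $\operatorname{rad}$ is injective on $\mathcal R$. Its image is given by Theorem 6.1. $\Box$

## 8. Appendix: Index of notation

| Symbol | Meaning | Section |
|---|---|---|
| $F$, $Z$ | locally finite part and center of $U$ | 1 |
| $\mathcal A(V,V')$ | $\operatorname{Hom}_U(V,V'\otimes F)$ | 1 |
| $\mathbb T$, $\mathbb A$ | tori with character lattices $P$ and $\Lambda=P(2\Sigma)$ | 1 |
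| $X$, $\mathcal H$ | quantum symmetric space and its $B$-invariants | 1 |
| $\varphi_\nu$, $\xi_\nu$, $h_\nu$ | invariant vector, invariant covector, highest weight vector | 1 |
| $\mathcal D$, $\mathcal R$ | differential operators and their Hamiltonian reduction | 2 |
| $I$, $S$ | $F\cap U\check B_+$ and $F/I$ | 2 |
| $\mathcal Z$, $\bar Z$ | ring of eigenvalues and the image of $Z$ in it | 2 |
| $\mathcal R_n$, $N(n)$ | filtration of $\mathcal R$ and the bound on its rank | 3 |
| $\mathcal T_n$, $\operatorname{sym}_\lambda$ | operators satisfying (4.1) and their symbols | 4 |
| $\mathbf H$, $\mathbf e$ | double affine Hecke algebra and symmetrizer | 6 |
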